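\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{parskip,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\two}{\mathrm{I\!I}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp volume comparison for positive scalar curvature]{Sharp volume comparison for closed three-manifolds with positive scalar curvature and large fundamental group}
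\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bishop's sharp volume bound, with its rigidity statement, follows from a positive lower bound on the scalar curvature and an arbitrary negative lower bound on the Ricci curvature, on all but finitely many three-dimensional spherical space forms.
With no assumption on the Ricci curvature, the bound can fail on a space form of order $N\geq 3$ only if some embedded sphere has isoperimetric ratio less than $1/N$.
We also obtain asymptotically sharp Myers, L\'evy--Gromov and Lichnerowicz theorems for scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

If a closed, connected three-manifold has $\ric\geq 2kg$ with $k>0$, then Bishop's theorem, applied to its universal cover, gives
\begin{equation}\label{eq:bishop}
\vol(M,g)\leq \frac{2\pi^2}{k^{3/2}\,|\pi_1(M)|},
\end{equation}
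with equality only in constant curvature $k$.
The condition $\scal\geq 6k$ gives no volume bound at all, since one may attach a long two-sphere cylinder to any such manifold \cite{GL}.
We ask what must be added to it in order to recover \eqref{eq:bishop}.
Bray's football theorem \cite{Bray} adds a \emph{positive} lower bound on the Ricci curvature, and on $\S^3$ positivity is necessary.
We show that \emph{any} lower bound on the Ricci curvature suffices once the fundamental group is finite and large enough.
This will follow from a first theorem, which identifies the only way in which \eqref{eq:bishop} can fail.

\subsection{The first volume comparison.}
When $\pi_1(M)$ is finite, every embedded two-sphere $S\subset M$ cuts $M$ into two pieces.
We write $v(S)$ for the smaller of their volumes.

\begin{theorem}\label{th:first}
Let $(M,g)$ be a closed, connected Riemannian three-manifold with $\scal\geq 6k$ for some $k>0$, whose fundamental group has finite order $N\geq3$.
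Suppose that
\[
\vol(M,g)\geq \frac{2\pi^2}{k^{3/2}N}.
\]
Then either $g$ has constant curvature $k$, or $M$ contains a smoothly embedded two-sphere $S$ with
\begin{equation}\label{eq:bubble}
\area(S)^3<\frac{36\pi}{N}\,v(S)^2 .
\end{equation}
\end{theorem}

The constant $36\pi$ is the Euclidean isoperimetric constant.
Thus \eqref{eq:bubble} describes a ``bubble'', whose isoperimetric ratio is less than $1/N$ times that of a Euclidean ball.
A long capped cylinder is the basic example.
Nothing is assumed about the Ricci curvature, or about surfaces of positive genus.
A round quotient has no bubbles: there, $S$ bounds a ball which lifts to $\S^3$, the volume $v(S)$ is at most one sixth of that of $\S^3$, and the isoperimetric inequality of $\S^3$ gives $\area(S)^3\geq 18\pi\,v(S)^2$.

\subsection{Proof and context discussion for Theorem \ref{th:first}.}
Our starting point is the work of Manea \cite{Manea}, who found sharp monotone quantities along the level sets of Green's function $G$ of $-\Delta+3k/4$ when $\scal\geq6k$.
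He needs these level sets to be connected, in order to bound their Euler characteristic.
For his second formula, he also excludes long cylinders by assuming that $G\geq\sqrt k/2$, and he notes that this gives the non-sharp bound $k^{3/2}\vol(M,g)\leq 32\pi/3$.
We do not use his formulae, but we face the same two difficulties.

We deal with the first by using isoperimetric surfaces, for which each component can be varied separately.
Take $k=1$, and let $I$ be the isoperimetric profile of $M$, normalized by the total volume.
If an isoperimetric surface has \emph{one} component of positive genus, then at the corresponding volume
\begin{equation}\label{eq:intro-ode}
I\,I''\leq -3-\tfrac34(I')^2
\end{equation}
in the barrier sense, whatever the other components are.
This is stronger than the inequality $II''\leq-2-\frac12(I')^2$ which follows from $\ric\geq2g$.
Hence only spheres can violate a L\'evy--Gromov inequality.
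In the absence of bubbles we obtain such an inequality, and rearrangement turns it into a lower bound for Perelman's entropy in terms of the volume.
Ricci flow with surgery bounds the same entropy from above by that of the round quotient.
The two bounds together prove the theorem.

Differential inequalities for the profile go back to Bavard and Pansu \cite{BP}; Bray \cite{Bray} combined them with the Gauss--Bonnet Theorem, and Bayle \cite{Bayle} used them to prove the L\'evy--Gromov inequality.
Jiang, Li and Wang \cite{JLW} recently used rearrangement and Perelman's entropy in their work on Bray's conjecture, in the setting of positive Ricci curvature.
Our treatment of the surgeries follows Perelman's argument for the first eigenvalue of $-4\Delta+\scal$ in \cite[Section 8]{P2}; see also \cite{Zhang}.

\subsection{The second volume comparison.}
A bubble in $M$ lifts to $N$ disjoint bubbles in the universal cover.
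We will show that a lower bound on the Ricci curvature leaves no room for them when $N$ is large.
This gives our main result.

\begin{theorem}\label{th:second}
For every $\Lambda\geq0$ there is a number $N_0(\Lambda)$ with the following property.
Let $(M,g)$ be a closed, connected Riemannian three-manifold with
\[
\scal\geq 6k,\qquad \ric\geq-\Lambda k\,g
\]
for some $k>0$, and suppose that $\pi_1(M)$ has a finite subgroup of order at least $N_0(\Lambda)$.

Then $\pi_1(M)$ is finite and \eqref{eq:bishop} holds, with equality if and only if $g$ has constant curvature $k$.
One may take $N_0(\Lambda)=e^{C(1+\sqrt\Lambda)}$ for a universal constant $C$.
\end{theorem}

Bray proved \eqref{eq:bishop} under the assumptions $\scal\geq6k$ and $\ric\geq2\varepsilon_0kg$.
His optimal $\varepsilon_0$ is numerically about $0.134$, and Gursky and Viaclovsky \cite{GV} showed that $\varepsilon_0\leq1/2$.
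For higher dimensions see \cite{JLW,Kwong}, and for metrics close to a stable Einstein metric see \cite{Yuan}.
All these results concern positive Ricci curvature when the model is a sphere.
In Theorem \ref{th:second} the lower bound may be as negative as one likes, and the conclusion is still exact.
The finiteness of $\pi_1(M)$ is in the spirit of the expectation, discussed in \cite{Xu,HL}, that a large spherical summand forces any essential sphere to be small.

The hypotheses cannot be dropped.
Long capped cylinders give metrics on $\S^3$ and $\R\mathbb P^3$ with $\ric\geq0$, $\scal\geq6$ and arbitrarily large volume.
By taking connected sums with such spheres, one sees that $N_0$ must depend on $\Lambda$.
The dimension matters as well.
For odd $n\geq5$, cap off $[0,\ell]\times\S^1\times\S^{n-2}$ by $D^2\times\S^{n-2}$ and $\S^1\times D^{n-1}$.
This gives $U(1)\times U(\frac{n-1}2)$-invariant metrics on $\S^n$ with non-negative sectional curvature, $\scal\geq n(n-1)$ and arbitrarily large volume, and they descend to every lens space.
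We do not know the optimal $N_0(\Lambda)$; in particular, we do not know whether one may take $N_0(0)=3$.

Passing to quotients, we can also remove all assumptions on the Ricci curvature and on the order of the group for metrics with a symmetry.

\begin{corollary}\label{cor:killing}
Let $(M,g)$ be a closed, connected three-manifold with finite fundamental group and $\scal\geq6k>0$.
If $g$ has a nowhere vanishing Killing field, then \eqref{eq:bishop} holds, with equality only in constant curvature $k$.
\end{corollary}

This applies, for instance, to every metric on $\S^3$ invariant under the Hopf action.
For that action, the corresponding bound on the equivariant Yamabe invariant is due to Ammann, Madani and Pilca \cite{AMP}.

\subsection{Diameter, spectrum and Green's function.}
The other classical comparison theorems also survive, with a new model.
Writing $V=\vol(M,g)$, define
\[
I(x):=\inf\bigl\{\area(\partial\Omega)/V:\ \Omega\subset M,\ \vol(\Omega)=xV\bigr\},\qquad 0<x<1,
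\]
and let $I_0$ be this function for the unit sphere $\S^3$.
Let $J$ be the probability density on $(-\pi/3,\pi/3)$ proportional to $\cos^{4/3}(3t/2)$, and define $I_*$ by $I_*\bigl(\int_{-\pi/3}^tJ\bigr)=J(t)$.
Then $I_*$ satisfies \eqref{eq:intro-ode} with equality.
We denote by $\lambda_1$ the first non-zero eigenvalue of $-\Delta$.

\begin{theorem}\label{th:third}
For all $\Lambda\geq0$ and $\varepsilon>0$ there is a number $N_1(\Lambda,\varepsilon)$ such that every closed, connected three-manifold with $\scal\geq6$, $\ric\geq-\Lambda g$ and $N_1\leq|\pi_1(M)|<\infty$ satisfies
\[
\diam(M,g)\leq\frac{2\pi}3+\varepsilon,\qquad I\geq\max\{I_0,\,I_*-\varepsilon\},\qquad \lambda_1(M,g)\geq\frac{21}4-\varepsilon .
\]
The numbers $2\pi/3$ and $21/4$ and the function $I_*$ are optimal.
\end{theorem}

The number $2\pi/3$ is the one in Gromov's inequality for the width of toric bands \cite{Gromov}.
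Finally, the lower bound on Green's function assumed in \cite{Manea} holds automatically in our setting, with an additional factor of $|\pi_1(M)|$.

\begin{corollary}\label{cor:green}
Under the hypotheses of Theorem \ref{th:second}, for every $p\in M$, the solution of $(-\Delta+3k/4)G=4\pi\delta_p$ satisfies
\[
G\geq\frac{\pi^2}{k\vol(M,g)}\geq\frac{\sqrt k}{2}\,|\pi_1(M)|.
\]
\end{corollary}

\subsection{Organization of the paper.}
Theorems \ref{th:first} and \ref{th:second} are proved in Sections \ref{sec:first} and \ref{sec:second}.
Section \ref{sec:app} contains the proofs of the two corollaries and of the inequalities in Theorem \ref{th:third}.
Appendix \ref{app:entropy} establishes the upper bound for the entropy, and Appendix \ref{app:optimal} the optimality in Theorem \ref{th:third}.
By scaling, we take $k=1$ from now on.

\section{The proof of Theorem \ref{th:first}}\label{sec:first}

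Throughout this section, $(M,g)$ is a closed, connected three-manifold with $\scal\geq6$, volume $V$, and fundamental group of finite order $N$.
In particular, $M$ is orientable.

We use the following standard facts (see \cite{BM,Ros}).
The profile $I$ is positive, continuous and symmetric about $1/2$, and $I(x)\sim(36\pi/V)^{1/3}x^{2/3}$ as $x\downarrow0$.
The infimum defining $I(x)$ is attained by a domain whose boundary is smooth, possibly disconnected, and of constant mean curvature.
If $f\in H^1(M)$ and $f^*$ is its decreasing rearrangement on $(0,1)$ with respect to the normalized volume, then
\begin{equation}\label{eq:PS}
\frac1V\int_M\|\nabla f\|^2\geq\int_0^1 I(x)^2\,(f^*)'(x)^2\dd x .
\end{equation}
On the unit sphere, $I_0(x)=\frac2\pi\sin^2t$, where $t$ is the radius of the ball with volume fraction $x$.
Hence $I_0'=2\cot t$ and $(I_0^{3/2})'=\sqrt{18/\pi}\,\cos t$, which gives
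\begin{equation}\label{eq:I0}
I_0I_0''=-2-\tfrac12(I_0')^2,\qquad I_0(x)\leq(18/\pi)^{1/3}x^{2/3}.
\end{equation}
The ratio of the two sides of the last inequality tends to one as $x\downarrow0$.

We begin with the precise form of \eqref{eq:intro-ode}.

\begin{lemma}\label{lem:touch}
Let $\Omega$ be an isoperimetric domain of volume $x_0V$, and suppose that some component of $\partial\Omega$ is not a sphere.
If $F$ is a $C^2$ function with $F\leq I$ near $x_0$ and $F(x_0)=I(x_0)$, then
\[
FF''\leq-3-\tfrac34(F')^2\qquad\text{at }x_0 .
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be such a component, with outer unit normal $n$, second fundamental form $\two$, constant mean curvature $H$ and Gauss curvature $K$.
Move $\Sigma$ along $n$ with unit speed, and keep the other components fixed.
Let $\psi(x)$ be the boundary area of the resulting domain of volume $xV$, divided by $V$.
The variation formulae give
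\[
\psi(x_0)=\frac{\area(\partial\Omega)}V,\qquad \psi'(x_0)=H,\qquad \psi''(x_0)=-\frac{V}{\area(\Sigma)^2}\int_\Sigma\bigl(\|\two\|^2+\ric(n,n)\bigr).
\]
By the traced Gauss equation and the inequality $\|\two\|^2\geq H^2/2$,
\[
\|\two\|^2+\ric(n,n)=\tfrac12\bigl(\scal+H^2+\|\two\|^2\bigr)-K\geq3+\tfrac34H^2-K .
\]
Since $\int_\Sigma K\leq0$ and $\area(\Sigma)\leq\area(\partial\Omega)$, it follows that $\psi\psi''\leq-3-\frac34H^2$ at $x_0$.
Finally, $F\leq I\leq\psi$ near $x_0$, with equality at $x_0$.
Thus $F'=H$ and $F''\leq\psi''$ at that point.
\end{proof}

The remaining case, in which all boundary components are spheres, reduces to that of a single sphere.

\begin{lemma}\label{lem:spheres}
Suppose that $\area(S)\geq c\,v(S)^{2/3}$ for every embedded sphere $S\subset M$.
If every boundary component of a smooth domain $\Omega$ is a sphere, then
\[
\area(\partial\Omega)\geq c\,\min\{\vol(\Omega),V-\vol(\Omega)\}^{2/3}.
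\]
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the components of $M\setminus\partial\Omega$ and whose edges are the components of $\partial\Omega$.
It is a tree, since every sphere separates $M$.
Weighting the vertices by their volumes, we find a vertex $U$ such that every component of $M\setminus U$ has volume at most $V/2$.
The volumes of these components are therefore $v(S_1),\dots,v(S_m)$, where $S_1,\dots,S_m$ are the boundary spheres of $U$.
Either $\Omega$ or its complement is disjoint from $U$, and so has volume at most $\sum_iv(S_i)$.
The claim follows because $\area(\partial\Omega)\geq c\sum_iv(S_i)^{2/3}\geq c\bigl(\sum_iv(S_i)\bigr)^{2/3}$.
\end{proof}

Together, the two lemmas give a L\'evy--Gromov inequality.

\begin{proposition}\label{prop:LG}
Suppose that $\area(S)^3\geq36\pi\beta\,v(S)^2$ for some $\beta>0$ and every embedded sphere $S\subset M$.
Then
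\[
I\geq\kappa I_0,\qquad\text{where }\ \kappa:=\min\bigl\{1,\,(2\pi^2\beta/V)^{1/3}\bigr\}.
\]
\end{proposition}

\begin{proof}
Small geodesic spheres show that $\beta\leq1$.
Hence the limit $(2\pi^2/V)^{1/3}$ of $I/I_0$ at either endpoint is at least $\kappa$.
Suppose that $\theta:=\inf I/I_0<\kappa$.
Then the infimum is attained at some $x_0\in(0,1/2]$; let $\Omega$ be a corresponding isoperimetric domain.
If $\partial\Omega$ consisted of spheres, then Lemma \ref{lem:spheres} and \eqref{eq:I0} would give
\[
I(x_0)\geq(36\pi\beta/V)^{1/3}x_0^{2/3}\geq\kappa\,(18/\pi)^{1/3}x_0^{2/3}\geq\kappa I_0(x_0),
\]
which is false.
So Lemma \ref{lem:touch} applies to $F=\theta I_0$.
By \eqref{eq:I0}, it says that $-2\theta^2-\frac12(F')^2\leq-3-\frac34(F')^2$ at $x_0$, and this is impossible because $\theta<1$.
\end{proof}

We now turn to Perelman's entropy \cite{P1}.
For $\tau>0$ and $w\in H^1(M)$ with $\int_Mw^2=1$, put
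\[
\W(g,w,\tau):=\int_M\Bigl(\tau\bigl(4\|\nabla w\|^2+\scal\,w^2\bigr)-w^2\log w^2\Bigr)-\frac32\log(4\pi\tau)-3,
\]
and let $\mu(g,\tau):=\inf_w\W(g,w,\tau)$ and $\nu(g):=\inf_\tau\mu(g,\tau)$.
For a metric of constant curvature one, constant $w$ and $\tau=1/4$, the value of $\W$ is
\[
\nu_N:=\log\frac{2\pi^2}N-\frac32\log(\pi e)<0 .
\]
The following upper bound is proved in Appendix \ref{app:entropy}.

\begin{proposition}\label{prop:upper}
Let $g$ be a metric of positive scalar curvature on a closed, connected three-manifold whose fundamental group has finite order $N\geq3$.
Then $\nu(g)\leq\nu_N$, and equality implies that $g$ has constant curvature.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:first}]
Suppose that $V\geq2\pi^2/N$ and that no sphere satisfies \eqref{eq:bubble}.
Proposition \ref{prop:LG}, with $\beta=1/N$, gives $I\geq\kappa I_0$, where
\[
\kappa\leq1,\qquad\kappa^3V=2\pi^2/N .
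\]
Let $w\in H^1(M)$ have $\int_Mw^2=1$.
Put $f:=\sqrt V\,|w|$, and regard $f^*$ as a radial function on $\S^3$.
Let $E:=\int_0^1I_0^2\,((f^*)')^2$ be its Dirichlet energy with respect to the normalized volume of $\S^3$.
By \eqref{eq:PS},
\begin{equation}\label{eq:F}
\mathcal F:=\int_M\bigl(4\|\nabla w\|^2+\scal\,w^2\bigr)\geq4\kappa^2E+6\geq6\kappa^2\bigl(1+\tfrac23E\bigr).
\end{equation}
We have $\int_0^1(f^*)^2=1$, so the logarithmic entropy-energy inequality on the unit sphere (\cite[Theorem 6.8.1]{BGL}, with curvature $2$ and dimension $3$) gives
\begin{equation}\label{eq:LS}
\int_Mw^2\log w^2+\log V=\int_0^1(f^*)^2\log(f^*)^2\leq\frac32\log\bigl(1+\tfrac23E\bigr).
\end{equation}
The function $\tau\mapsto\W(g,w,\tau)$ is smallest at $\tau=3/(2\mathcal F)$.
Hence \eqref{eq:F} and \eqref{eq:LS} imply that, for every $\tau>0$,
\[
\W(g,w,\tau)\geq\frac32\log\frac{\mathcal F}{6\pi e}-\int_Mw^2\log w^2\geq\log(\kappa^3V)-\frac32\log(\pi e)=\nu_N .
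\]
Thus $\nu(g)\geq\nu_N$, and $g$ has constant curvature by Proposition \ref{prop:upper}.
This curvature is at least one because $\scal\geq6$, and at most one because $V\geq2\pi^2/N$.
\end{proof}

\section{The proof of Theorem \ref{th:second}}\label{sec:second}

The main step is a bound on the diameter of the universal cover.
We need the following standard consequence of Gromov's $\mu$-bubble construction, and we recall the argument in order to fix the constants.

\begin{lemma}\label{lem:mu}
Let $X$ be a complete, connected, oriented three-manifold with $\scal\geq6$, let $A\subset X$ be compact and non-empty, and let $L>2\pi/3$.
Then there is a compact smooth domain $\Omega$, which contains $A$ in its interior and lies in the open $L$-neighbourhood of $A$, all of whose boundary components are spheres.
If $L=4$, these spheres may be taken to have diameter at most $4$.
\end{lemma}

\begin{proof}
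If the $L$-neighbourhood of $A$ is all of $X$, take $\Omega=X$.
Otherwise, choose $b<3/2$ with $\pi/b<L$.
Smoothing the distance from $A$, we find a function $\phi$ with $\|\nabla\phi\|\leq1$ and regular values $\pm\pi/2b$, such that $\phi<-\pi/2b$ on $A$ and $\phi>\pi/2b$ outside the $L$-neighbourhood.
On the band $\{|\phi|<\pi/2b\}$, put $h:=-\frac43b\tan(b\phi)$.
There is a smooth, stable $\mu$-bubble $\partial\Omega$ with mean curvature $h$ which separates the two ends of the band (see \cite[Section 5]{Gromov} and \cite[Section 3]{CL}).
On each of its components, stability gives
\[
\int\bigl(\|\nabla f\|^2+Kf^2\bigr)\geq\int\bigl(3+\tfrac34h^2-\|\nabla h\|\bigr)f^2\geq\sigma\int f^2,\qquad\sigma:=3-\tfrac43b^2>0 .
\]
Taking $f=1$ shows that the component is a sphere.
The inequality $-\Delta+K\geq\sigma$ also bounds its diameter by $2\pi/\sqrt{3\sigma}$, by the argument of Schoen and Yau \cite{SY} (see also \cite{Gromov}).
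For $L=4$, we take $b=1$.
\end{proof}

We will repeatedly use one elementary remark.
If $H_1(X;\R)=0$, then every boundary sphere of $\Omega$ separates $X$.
A path from the interior of $\Omega$ to its exterior crosses some boundary sphere an odd number of times, so this single sphere separates the endpoints of the path.

\begin{proposition}\label{prop:diam}
There is a universal constant $C$ with the following property.
Let $M$ be a closed, connected three-manifold with $\scal\geq6$ and $\ric\geq-\Lambda g$, and suppose that $\pi_1(M)$ has a finite subgroup of order at least $e^{C(1+\sqrt\Lambda)}$.
Then the universal cover $\widetilde M$ has diameter at most $66$.
\end{proposition}

\begin{proof}
Let $\Gamma$ consist of the orientation-preserving elements of the given subgroup, in which it has index at most two.

We first find an orbit of bounded diameter.
Fix $o\in\widetilde M$, and let $x$ minimize the proper, $\Gamma$-invariant function $e(z):=\max_{\gamma\in\Gamma}\dist(z,\gamma o)$.
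Suppose that $\dist(x,x')>14$ for some $x'\in\Gamma x$.
Lemma \ref{lem:mu}, with $A=\overline B(x,5)$ and $L=4$, gives a sphere $S$ of diameter at most $4$ which separates $x$ from $x'$ and has distance at least $5$ from both.
Pick $z\in S$.
For any $y\in\widetilde M$, a minimizing geodesic from $y$ to one of the points $x,x'$ meets $S$.
Hence
\[
\dist(z,y)\leq4+\max\{\dist(x,y),\dist(x',y)\}-5 .
\]
Letting $y$ range over $\Gamma o$, we get $e(z)\leq e(x)-1$, a contradiction.
Thus $\diam(\Gamma x)\leq14$.

Next, apply Lemma \ref{lem:mu} in $X=\widetilde M/\Gamma$, with $L=4$ and with $A$ the image of $\overline B(x,14)$.
We may assume that the resulting domain $\Omega$ is connected.
The preimage of $A$ in $\widetilde M$ is connected, and hence so is the preimage $\widetilde\Omega$ of $\Omega$.
Moreover, $\widetilde\Omega\subset B(x,32)$.

Each boundary sphere of $\Omega$ has $|\Gamma|$ disjoint lifts, so $\Gamma$ acts freely on the set of boundary spheres of $\widetilde\Omega$.
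Each of these spheres separates $\widetilde M$, so each component of $\widetilde M\setminus\widetilde\Omega$ is bounded by exactly one of them.
It follows that $\Gamma$ acts freely on the set of these components.

Suppose that some point $y$ has distance exactly $1$ from $\widetilde\Omega$.
The balls $B(\gamma y,1)$, $\gamma\in\Gamma$, then lie in different components of $\widetilde M\setminus\widetilde\Omega$.
So they are disjoint, and they are all isometric and contained in $B(y,67)$.
The Bishop--Gromov inequality gives
\[
|\Gamma|\leq\frac{\vol B(y,67)}{\vol B(y,1)}\leq e^{C_1(1+\sqrt\Lambda)}
\]
with $C_1$ universal, which contradicts the hypothesis if $C$ is large enough.
Hence no such point exists, and $\widetilde M\subset B(x,33)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:second}]
By Proposition \ref{prop:diam}, $\widetilde M$ is compact, so $N:=|\pi_1(M)|$ is finite.
Since $\widetilde M$ has diameter at most $66$ and $\ric\geq-\Lambda g$, the isoperimetric inequality of B\'erard, Besson and Gallot \cite{BBG} applies.
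It gives a constant $c=c(\Lambda)\geq e^{-C_2(1+\sqrt\Lambda)}$, with $C_2$ universal, such that
\[
\area(\partial U)^3\geq c^3\vol(\widetilde M)\vol(U)^2
\]
for every domain $U\subset\widetilde M$ with at most half of the total volume.

Let $S\subset M$ be an embedded sphere.
A finite group is not a non-trivial free product, so by van Kampen's theorem one side of $S$ is simply connected.
This side lifts isometrically to a domain $U\subset\widetilde M$ with $v(S)\leq\vol(U)\leq V=\vol(\widetilde M)/N$.
Therefore
\begin{equation}\label{eq:nobubble}
\area(S)^3\geq c^3NV\,v(S)^2 .
\end{equation}

We choose $N_0(\Lambda)\geq3$ so that, in addition to the requirement of Proposition \ref{prop:diam},
\begin{equation}\label{eq:N0}
N_0(\Lambda)\geq\frac{18}{\pi c^3}.
\end{equation}
If $V\geq2\pi^2/N$, then \eqref{eq:nobubble} and \eqref{eq:N0} give $\area(S)^3\geq2\pi^2c^3v(S)^2\geq(36\pi/N)\,v(S)^2$ for every embedded sphere.
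By Theorem \ref{th:first}, $g$ has constant curvature one.
Conversely, a metric of constant curvature one has volume $2\pi^2/N$.
\end{proof}

\section{Applications of Theorems \ref{th:first} and \ref{th:second}}\label{sec:app}

We start with the symmetric case.

\begin{proof}[Proof of Corollary \ref{cor:killing}]
The closure of the flow of the Killing field is a torus of isometries.
Approximating within its Lie algebra, we obtain an isometric circle action without fixed points.
This action has only finitely many isotropy groups, all finite, so the subgroup $\Z/m\Z\subset\S^1$ acts freely for every large prime $m$.
Choose $\Lambda$ with $\ric\geq-\Lambda g$.
The quotient of $M$ by $\Z/m\Z$ satisfies the same curvature bounds, its volume is $V/m$, and its fundamental group has order $m|\pi_1(M)|$.
For large $m$, Theorem \ref{th:second} applies to it and gives the claim.
\end{proof}

For the rest of this section, we assume the hypotheses of Theorem \ref{th:second}.
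By \eqref{eq:nobubble}, we may take $\beta=c^3NV/36\pi$ in Proposition \ref{prop:LG}.
Then $\kappa=1$ by \eqref{eq:N0}, and so
\begin{equation}\label{eq:LG}
I\geq I_0 .
\end{equation}

\begin{proof}[Proof of the inequalities in Theorem \ref{th:third}]
We may assume that $N\geq N_0(\Lambda)$.

\emph{The diameter.}
Since $\diam\widetilde M\leq66$, the Bishop--Gromov inequality bounds the number of disjoint balls of radius $\varepsilon/4$ in $\widetilde M$ in terms of $\Lambda$ and $\varepsilon$.
If $N$ exceeds this bound, then every $x\in M$ lies on a non-contractible loop $c_x$ of length less than $\varepsilon/2$.
Suppose that $\dist(x,y)>2\pi/3+\varepsilon$.
Lemma \ref{lem:mu}, with $A=c_x$ and $L=2\pi/3+\varepsilon/2$, gives a sphere which separates $c_x$ from $c_y$.
This is impossible, because one side of the sphere is simply connected.

\emph{The profile.}
As $J'/J=-2\tan(3t/2)$, we have $I_*I_*''=-3-\frac34(I_*')^2$.
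Also, $I_*<1$, because $\int\cos^{4/3}(3t/2)\dd t\geq\int\cos^2(3t/2)\dd t=\pi/3>1$, the integrals being over $(-\pi/3,\pi/3)$.
For $0<\eta<1/2$, put
\[
F_\eta(x):=(1-2\eta)\,I_*\Bigl(\frac{x-\eta}{1-2\eta}\Bigr)\quad\text{on }(\eta,1-\eta),
\]
and extend $F_\eta$ by zero.
On $(\eta,1-\eta)$ it satisfies the same differential equation as $I_*$, and $F_\eta\to I_*$ uniformly as $\eta\downarrow0$.
We claim that
\begin{equation}\label{eq:Feta}
I\geq F_\eta\qquad\text{whenever }c^3N\eta^2\geq1 .
\end{equation}
Otherwise, $I/F_\eta$ attains a minimum $\theta<1$ at some $x_0\in(\eta,1/2]$.
By \eqref{eq:nobubble} and Lemma \ref{lem:spheres}, a domain of volume $x_0V$ bounded by spheres has
\[
\area(\partial\Omega)/V\geq cN^{1/3}x_0^{2/3}\geq1>I(x_0).
\]
So Lemma \ref{lem:touch} applies to $F=\theta F_\eta$.
But $FF''=-3\theta^2-\frac34(F')^2>-3-\frac34(F')^2$, a contradiction.
Together, \eqref{eq:LG} and \eqref{eq:Feta} give the stated bound on $I$.

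\emph{The eigenvalue.}
Suppose that there is a sequence of such manifolds with $N\to\infty$ and $\lambda_1\leq\lambda<21/4$.
Let $u_j$ be the rearrangements of their first eigenfunctions, normalized so that $\int_0^1u_j=0$ and $\int_0^1u_j^2=1$.
By \eqref{eq:PS}, \eqref{eq:LG} and \eqref{eq:Feta},
\[
\int_0^1\max\{I_0,F_{\eta_j}\}^2\,(u_j')^2\leq\lambda
\]
for a sequence $\eta_j\to0$.
Viewed as radial functions on $\S^3$, the $u_j$ are bounded in $H^1$.
A subsequence therefore converges in $L^2(0,1)$, and weakly in $H^1_{\mathrm{loc}}(0,1)$, to a function $u$ with
\[
\int_0^1u=0,\qquad\int_0^1u^2=1,\qquad\int_0^1I_*^2\,(u')^2\leq\lambda .
\]
In the variable $t$, the last integral is the Dirichlet form of the operator $-\partial_t^2+2\tan(3t/2)\,\partial_t$ on $L^2(J\dd t)$.
The eigenfunctions of this operator are the Gegenbauer polynomials in $\sin(3t/2)$, with eigenvalues $\frac94j(j+\frac43)$, $j\geq0$.
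Its spectral gap is thus $21/4$, a contradiction.
\end{proof}

Lastly, we apply Talenti's method \cite{Talenti} to Green's function.

\begin{proof}[Proof of Corollary \ref{cor:green}]
Put $\Phi(x):=\int_0^xG^*$.
If $t$ is a regular value of $G$ and $\{G>t\}$ has volume $xV$, then integrating the equation over this set gives $\int_{G=t}\|\nabla G\|=4\pi-\frac34V\Phi(x)$.
The coarea formula and the Cauchy--Schwarz inequality then give $-I^2\Phi''\leq4\pi/V-\frac34\Phi$ almost everywhere; here $\Phi'=G^*$ is locally absolutely continuous.
Since $\Phi''\leq0$, it follows from \eqref{eq:LG} that
\[
-I_0^2\,\Phi''+\tfrac34\Phi\leq\frac{4\pi}V,\qquad\Phi(0)=0,\qquad\Phi(1)=\frac{16\pi}{3V}.
\]
Green's function of the unit sphere is $1/(2\sin(t/2))$, where $t$ is the distance from the pole.
Let $\Phi_0$ be the primitive of its rearrangement, multiplied by $2\pi^2/V$.
Then $\Phi_0$ satisfies the above with equality and has the same boundary values.
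The maximum principle gives $\Phi\leq\Phi_0$, and hence $\min G=\Phi'(1)\geq\Phi_0'(1)=\pi^2/V$.
The second inequality is Theorem \ref{th:second}.
\end{proof}

\appendix

\section{Perelman's entropy and Ricci flow with surgery}\label{app:entropy}

In this appendix, we prove Proposition \ref{prop:upper}.
Along a smooth Ricci flow, $\mu(g(t),T-t)$ is non-decreasing \cite{P1}.
The point is to show that the total loss at the surgeries can be made arbitrarily small.
Since $\nu$ is scale invariant, we may assume that $g$ is a normalized initial metric.

We use Perelman's Ricci flow with $\delta$-cutoff \cite[Sections 3--5]{P2}, for which \cite{KL} gives full details.
It depends on an accuracy $\epsilon$, which we fix to be a sufficiently small universal constant.
As $\scal>0$, the flow is extinct by a time $T_0$ depending only on $g$.
On $[0,T_0]$, there is a canonical neighbourhood scale $r(t)\in[r_0,1]$, with $r_0>0$ small and independent of $\delta$, such that the flow exists for every sufficiently small constant $\delta>0$.
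It has the following properties, where $\rho:=\delta r$.

\begin{enumerate}
\item Every point with $\scal\geq r^{-2}$ has a canonical neighbourhood, on which the values of $\scal$ are uniformly comparable.
A closed component consisting of such points is diffeomorphic to $\S^3$, $\R\mathbb P^3$, $\R\mathbb P^3\#\R\mathbb P^3$ or $\S^2\times\S^1$, or else it is a single canonical neighbourhood of almost constant positive curvature.
\item At a singular time, the metrics converge smoothly on an open set.
The components of this set which contain no point with $\scal\leq\rho^{-2}$ are discarded.
Each end of a remaining component is a horn, whose points are centres of $2\epsilon$-necks, and on whose boundary $\scal\leq2\rho^{-2}$.
\item Each of these horns is cut along a $\delta$-neck of radius $h\leq\delta\rho$ and capped off.
The retained metric is unchanged outside these necks and caps, on which $\scal$ is comparable to $h^{-2}$.
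Each cut decreases the volume by at least a fixed multiple of $h^3$.
\item The manifold before a surgery is recovered from the manifold after it by taking connected sums and adding summands of the types listed in (1).
A component which disappears entirely is itself of one of those types.
\end{enumerate}

Below, $C$ denotes constants which may depend on $g$, but not on $\delta$.
Since positive scalar curvature makes the volume decrease between surgeries, (3) gives
\begin{equation}\label{eq:sum}
\sum_{\text{surgeries}}h^4\leq\delta^2\sum_{\text{surgeries}}h^3\leq C\delta^2 .
\end{equation}

\begin{lemma}\label{lem:surgery}
Fix a compact interval $\mathcal T\subset(0,\infty)$, and let $\delta$ be small enough.
Let $(X^+,g^+)$ be a component obtained by surgery at time $t$ from a component $X^-$.
If $\tau\in\mathcal T$ and $\mu(g^+,\tau)\leq0$, then
\[
\limsup_{t'\uparrow t}\mu\bigl(g(t')|_{X^-},\,\tau+t-t'\bigr)\leq\mu(g^+,\tau)+Ch^4 ,
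\]
where $C$ and the smallness of $\delta$ depend also on $\mathcal T$.
\end{lemma}

\begin{proof}
We work on $(X^+,g^+)$.
By \cite{Rothaus}, $\mu:=\mu(g^+,\tau)$ is attained by a smooth function $w>0$, which satisfies
\begin{equation}\label{eq:EL}
\tau(-4\Delta w+\scal\,w)=w\log w^2+c_\mu w,\qquad c_\mu:=\mu+3+\tfrac32\log(4\pi\tau)\leq C .
\end{equation}
We first show that $w$ is very small near the caps.

Put $b:=2\rho^{-2}$, and let $a$ be a small universal multiple of $h^{-2}$ such that $\scal\geq a$ on the caps and on the necks where the cuts were made.
For small $\delta$, we have $a\geq4b$.
Define a Lipschitz function $\varrho$ to be $\min\{a,\max\{b,\scal\}\}$ on the caps and on the retained parts of the horns, and to be $b$ elsewhere.
Where $b<\varrho<a$, we have $\varrho=\scal$, and every point is the centre of a $2\epsilon$-neck.
Hence $\|\nabla\varrho\|^2\leq C_0\epsilon^2\varrho^3$ there, with $C_0$ universal.
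For $\psi:=\varrho^3-b^3$, we have $\varrho^6\leq2\psi^2+2b^6$, and so, if $\epsilon$ is small enough,
\begin{equation}\label{eq:psi}
4\|\nabla\psi\|^2\leq\tfrac14\scal\,\psi^2+ab^6 .
\end{equation}
Multiplying \eqref{eq:EL} by $\psi^2w$ and integrating, we obtain
\begin{equation}\label{eq:agmon}
Q:=\int\bigl(4\|\nabla(\psi w)\|^2+\scal\,\psi^2w^2\bigr)\leq4\int\|\nabla\psi\|^2w^2+C\int(1+\log_+w^2)\,\psi^2w^2 .
\end{equation}

On the support of $\psi$, the metric has uniformly bounded geometry at the scale $\scal^{-1/2}$, since each point lies in a neck or a cap.
A partition of unity and the local Sobolev inequality thus give $\|\psi w\|_{L^6}^2\leq CQ$.
For every $\eta>0$, we have $1+\log_+w^2\leq\eta w^{4/3}+C_\eta$.
Using H\"older's inequality, $\|w\|_{L^2}=1$, and the bound $\scal\geq b$ on the support of $\psi$, we find that
\[
\int(1+\log_+w^2)\,\psi^2w^2\leq\eta\|\psi w\|_{L^6}^2+\frac{C_\eta}b\,Q\leq\Bigl(C\eta+\frac{C_\eta}b\Bigr)Q .
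\]
Choose first $\eta$ and then $\delta$ small, so that the last term in \eqref{eq:agmon} is at most $Q/4$.
Then \eqref{eq:psi} gives $Q\leq2ab^6$.
Now $\psi\geq a^3/10$ where $\varrho\geq a/2$, and $r_0h\leq\delta r_0\rho\leq\rho^2$.
Therefore
\begin{equation}\label{eq:decay}
\int_{\varrho\geq a/2}\scal\,w^2\leq\frac{200\,b^6}{a^5}\leq C\,\frac{h^{10}}{\rho^{12}}\leq Ch^4 .
\end{equation}

Let $0\leq\chi\leq1$ be a function of $\varrho$ which equals one where $\varrho\leq a/2$, vanishes where $\varrho\geq3a/4$, and satisfies $\|\nabla\chi\|^2\leq C\scal$.
By \eqref{eq:decay}, the number $m:=\int\chi^2w^2$ lies in $[1/2,1]$.
Multiplying \eqref{eq:EL} by $\chi^2w$ and integrating gives
\[
\W\bigl(g^+,\chi w/\sqrt m,\tau\bigr)=\mu+\log m+\frac1m\int\bigl(4\tau\|\nabla\chi\|^2-\chi^2\log\chi^2\bigr)w^2\leq\mu+Ch^4,
\]
again by \eqref{eq:decay}.
The function $\chi w$ has compact support in the unchanged region, where $g(t')\to g^+$ smoothly.
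After normalization it is a test function for $g(t')$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
The group $\pi_1(M)$ is finite of order at least three.
So, by (4), the flow has exactly one component $X_t$ with this fundamental group, up to the time at which that component disappears.
Initially, $\scal<r_0^{-2}$.
Shortly before $X_t$ disappears, $\min_{X_t}\scal>r_0^{-2}$, by (2).

Whenever $\min_{X_t}\scal\geq r_0^{-2}$, property (1) shows that $X_t$ has almost constant positive curvature.
This cannot be the case immediately after $X_t$ has been cut, since it then contains both a point with $\scal\leq\rho^{-2}$ and a cap of scale $h\leq\delta\rho$.
Consequently, there is a time $t_1$ at which $X_{t_1}$ has positive sectional curvature, $\min\scal=r_0^{-2}$, and curvature at most $Cr_0^{-2}$.

Continue the flow of $X_{t_1}$ smoothly, without surgery, up to its maximal time $T$.
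The curvature bound gives $T-t_1\geq C^{-1}$, and the lower bound on the scalar curvature gives $T\leq C$.
By Hamilton's theorem \cite{Hamilton}, $g(t)/4(T-t)$ converges to a metric of constant curvature one as $t\uparrow T$.
Using constant test functions and the monotonicity of $\mu$, we conclude that
\[
\mu\bigl(g(t_1)|_{X_{t_1}},T-t_1\bigr)\leq\nu_N .
\]

For $t\in[0,t_1]$, the numbers $T-t$ lie in a compact interval $\mathcal T\subset(0,\infty)$ independent of $\delta$.
We go backwards from $t_1$ to $0$, using monotonicity between the surgeries and Lemma \ref{lem:surgery} at each of them.
By \eqref{eq:sum}, the entropy stays below $\nu_N+C\delta^2$.
This is negative for small $\delta$, so the hypothesis of the lemma holds at every step.
Hence $\nu(g)\leq\mu(g,T)\leq\nu_N+C\delta^2$, and letting $\delta\downarrow0$ proves the inequality.

Suppose now that $\nu(g)=\nu_N$, and let $g(t)$ be the smooth Ricci flow starting at $g$.
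Fix a small $t>0$.
By what we have just proved, $\nu(g(t))\leq\nu_N<0$.
The continuous function $\tau\mapsto\mu(g(t),\tau)$ tends to $0$ as $\tau\downarrow0$ (see \cite[Section 3]{P1}), and to $+\infty$ as $\tau\to\infty$ because $\scal>0$.
So $\nu(g(t))$ is attained by some pair $(w,\tau)$.
Evolve $w^2$ back to time zero by the conjugate heat equation, and call the result $w_0^2$.
Then
\[
\nu_N=\nu(g)\leq\W(g,w_0,\tau+t)\leq\W(g(t),w,\tau)\leq\nu_N .
\]
The equality case of Perelman's monotonicity formula shows that $g$ is a gradient shrinking Ricci soliton.
By Ivey's theorem \cite{Ivey}, such a soliton on a closed three-manifold has constant curvature.
\end{proof}

\section{Optimality in Theorem \ref{th:third}}\label{app:optimal}

\begin{proposition}
For every $\varepsilon>0$ there is $\Lambda$ such that every lens space has a metric with $\scal\geq6$, $\ric\geq-\Lambda g$, and
\[
\diam\geq\frac{2\pi}3-\varepsilon,\qquad I\leq I_*+\varepsilon,\qquad\lambda_1\leq\frac{21}4+\varepsilon .
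\]
\end{proposition}

\begin{proof}
A lens space is obtained from the product of an interval and the flat torus $\R^2/s\Z^2$ by collapsing a primitive direction at each end.
Here $s>0$ will be chosen last.
For orthonormal coordinates $(x_1,x_2)$ on $\R^2$, the metric $\mathrm dt^2+f_1(t)^2\mathrm dx_1^2+f_2(t)^2\mathrm dx_2^2$ has
\begin{equation}\label{eq:scal}
\scal=-2H'-H^2-k_1^2-k_2^2,\qquad k_i:=f_i'/f_i,\qquad H:=k_1+k_2 .
\end{equation}
Fix $t_0<\pi/3$ close to $\pi/3$, and take $f_1=f_2=\cos^{2/3}(3t/2)$ on $[-t_0,t_0]$.
There, $\scal=6$, and the metric does not depend on the choice of orthonormal coordinates.
We describe the cap at $t_0$; the other one is analogous.

Choose the coordinates so that $\partial_{x_1}$ is the direction to be collapsed.
On a short interval $[t_0,t_1]$, let $k_2$ pass smoothly and monotonically to zero, and keep it zero afterwards.
Determine $H$, and hence $k_1$, from \eqref{eq:scal} and the condition $\scal=6$.
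The solution exists on $[t_0,t_1]$ if this interval is short enough, and $H$ is decreasing.
For $t\geq t_1$, the function $f_2$ is constant and $f_1''=-3f_1$.
So $f_1$ vanishes within distance $1/|H(t_0)|$ of $t_1$.

Near this zero, the metric is locally the product of a line and a surface of curvature $3$ with a cone point, whose angle is proportional to $s$.
For small $s$, the angle is less than $2\pi$.
We may then round off the cone point in an arbitrarily small neighbourhood, keeping the rotational symmetry and keeping the curvature at least $3$.
This gives a smooth metric on the lens space with $\scal\geq6$.
Its sectional curvature is non-negative for $|t|\geq t_1$, and for $|t|\leq t_1$ it is independent of $s$ and of the lens space.
Thus $\ric\geq-\Lambda g$, with $\Lambda$ depending only on the choices made on $[t_0,t_1]$.

The function $t$ is $1$-Lipschitz, so the diameter is at least $2t_0$.
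Its distribution has density proportional to $f_1f_2$, which is decreasing for $t\geq t_0$.
This density therefore converges uniformly to $J$ as $t_0\uparrow\pi/3$ and $t_1-t_0\downarrow0$.
The sublevel sets of $t$ now give the bound on $I$, and the test function $\sin(3t/2)$, minus its mean, gives the bound on $\lambda_1$.
\end{proof}

\begin{thebibliography}{AMP17}

\bibitem[AMP17]{AMP} B.~Ammann, F.~Madani and M.~Pilca, \emph{The $S^1$-equivariant Yamabe invariant of 3-manifolds}, Int. Math. Res. Not. (2017).

\bibitem[BGL14]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem[BP86]{BP} C.~Bavard and P.~Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986).

\bibitem[Bay04]{Bayle} V.~Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004).

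\bibitem[BBG85]{BBG} P.~B\'erard, G.~Besson and S.~Gallot, \emph{Sur une in\'egalit\'e isop\'erim\'etrique qui g\'en\'eralise celle de Paul L\'evy--Gromov}, Invent. Math. \textbf{80} (1985).

\bibitem[BM82]{BM} P.~B\'erard and D.~Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{15} (1982).

\bibitem[Bra97]{Bray} H.~Bray, \emph{The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, Ph.D. thesis, Stanford University, 1997.

\bibitem[CL24]{CL} O.~Chodosh and C.~Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. \textbf{199} (2024).

\bibitem[Gro23]{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, in: Perspectives in Scalar Curvature, Vol.~1, World Scientific, 2023.

\bibitem[GL80]{GL} M.~Gromov and H.~B.~Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. \textbf{111} (1980).

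\bibitem[GV04]{GV} M.~Gursky and J.~Viaclovsky, \emph{Volume comparison and the $\sigma_k$-Yamabe problem}, Adv. Math. \textbf{187} (2004).

\bibitem[Ham82]{Hamilton} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

\bibitem[HL26]{HL} S.~He and C.~Li, \emph{Capillary prisms, Coxeter gluing, and the $\pi_2$-systole of 3-manifolds with positive scalar curvature}, arXiv:2607.12305.

\bibitem[Ive93]{Ivey} T.~Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. \textbf{3} (1993).

\bibitem[JLW26]{JLW} X.~Jiang, M.~Li and Z.~Wang, \emph{On the proof of Bray's conjecture}, arXiv:2608.20215.

\bibitem[KL08]{KL} B.~Kleiner and J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. \textbf{12} (2008).

\bibitem[Kwo26]{Kwong} K.-K.~Kwong, \emph{An improved volume bound under Ricci and scalar curvature lower bounds}, arXiv:2608.19196.

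\bibitem[Man26]{Manea} C.~Manea, \emph{Sharp monotonicity for closed three-manifolds with positive scalar curvature}, arXiv:2608.29853.

\bibitem[Per02]{P1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per03]{P2} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[Ros05]{Ros} A.~Ros, \emph{The isoperimetric problem}, in: Global Theory of Minimal Surfaces, Clay Math. Proc. \textbf{2}, 2005.

\bibitem[Rot81]{Rothaus} O.~Rothaus, \emph{Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators}, J. Funct. Anal. \textbf{42} (1981).

\bibitem[SY83]{SY} R.~Schoen and S.-T.~Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem[Tal76]{Talenti} G.~Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{3} (1976).

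\bibitem[Xu23]{Xu} K.~Xu, \emph{A topological gap theorem for the $\pi_2$-systole of positive scalar curvature 3-manifolds}, arXiv:2307.01922.

\bibitem[Yua23]{Yuan} W.~Yuan, \emph{Volume comparison with respect to scalar curvature}, Anal. PDE \textbf{16} (2023).

\bibitem[Zha07]{Zhang} Q.~S.~Zhang, \emph{A uniform Sobolev inequality under Ricci flow}, Int. Math. Res. Not. (2007).

\end{thebibliography}

\end{document}
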